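# Tight bounds for the ordered hypergraph removal lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the worst-case growth of $1/\delta$ in Towsner's removal lemma for ordered $k$-uniform hypergraphs. For $k=2$ it is a tower of height $\Theta(1/\varepsilon)$. For $k\ge3$ it is $A_{k+1}(\Theta(1/\varepsilon))$, where $A_r$ is the $r$-th Ackermann function. We also construct a single graph for which the ordinary induced removal lemma requires a tower of height $\Omega(1/\varepsilon)$.

## 1. Introduction

Fix $k\ge2$ and a finite alphabet $\Sigma$. A *pattern* on $w$ vertices is a map $\binom{[w]}k\to\Sigma$. A *copy* of it in $\rho:\binom{[n]}k\to\Sigma$ is an increasing map $[w]\to[n]$ preserving all colours.

Towsner [18] proved that for every $\varepsilon>0$ there is $\delta>0$ with the following property. Any $\rho$ can be changed on fewer than $\varepsilon n^k$ sets so that each pattern on $w<1/\varepsilon$ vertices occurring in the result has at least $\delta n^w$ copies in $\rho$.

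Let $A_1(x)=2^x$, and let $A_{r+1}(x)$ be the result of applying $A_r$ to $1$ a total of $\lfloor x\rfloor$ times. Thus $A_2$ is the tower function and $A_3$ is the wowzer function.

**Previous upper bounds.** Towsner's proof is infinitary and gives no explicit bound. He remarks that unwinding it should give a bound at the level of $A_{k+1}$. The case $k=2$ is due to Alon, Ben-Eliezer and Fischer [1]. Their regularity lemma has at least wowzer-type cost, and they asked for a proof avoiding it.

Without an order, induced removal is due to Alon, Fischer, Krivelevich and Szegedy [2] for graphs, and to Rödl and Schacht [14] for hypergraphs. For graphs, Conlon and Fox [6] obtained a tower of height polynomial in $1/\varepsilon$. For non-induced graph removal, Fox [8] obtained height $O(\log(1/\varepsilon))$.

**Previous lower bounds.** For finitely many forbidden patterns, the classical lower bounds are quasi-polynomial [15]. The strongest I know of is $\exp(\Omega(\varepsilon^{-1/2}))$, for ordered binary matrices, due to OpenAI [12] and, with a smaller pattern, Wang [19]. Tower-type and Ackermann-type lower bounds were known for regularity lemmas [10, 11]. For infinite families the dependence can be arbitrarily bad [3].

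**Results.** Put $\kappa=2$ if $k=2$, and $\kappa=k+1$ if $k\ge3$.

**Theorem 1.** There is $C=C(k,\Sigma)$ such that the following holds for all $h\ge k$ and $0<\varepsilon<1$, with
$$1/\delta=A_\kappa\big(C(h+1/\varepsilon)\big).$$
Every $\rho:\binom{[n]}k\to\Sigma$ can be changed on fewer than $\varepsilon n^k$ sets so that each pattern on $w\le h$ vertices occurring in the result has at least $\delta n^w$ copies in $\rho$.

**Theorem 2.** For every $k\ge2$ there are $c>0$, an integer $h$, a finite alphabet and a family $\mathcal F$ of $h$-vertex patterns with the following property. For every small $\varepsilon$ and infinitely many $n$, some $\rho$ on $[n]$ has at most $n^h/A_\kappa(c/\varepsilon)$ copies of members of $\mathcal F$, but cannot be made $\mathcal F$-free by $\varepsilon n^k$ changes.

**Theorem 3.** There are a graph $H$ and $c>0$ with the following property. For every small $\varepsilon$ and infinitely many $n$, some $n$-vertex graph has at most $n^{|V(H)|}/A_2(c/\varepsilon)$ induced copies of $H$, but cannot be made induced-$H$-free by changing $\varepsilon n^2$ pairs.

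So the optimal bound in Towsner's theorem is $A_\kappa(\Theta(1/\varepsilon))$. For ordered graphs this is a full level below the previous bound. For $k\ge3$ the level he predicted is attained and necessary, so no primitive recursive bound holds for all $k$.

Theorem 1 applies to unordered graphs by ordering them arbitrarily. With Theorem 3, it shows that the worst-case tower height in the induced graph removal lemma is $\Theta(1/\varepsilon)$.

The graph $H$, and the alphabet for $k\ge3$, are very large. The lower bounds say nothing about non-induced removal.

**Sources of ideas.** The upper bound uses weak regularity [9, 20], nested increments and entropy [17], and repair by random representatives and Ramsey's theorem [2, 4, 6, 18]. The lower bound uses self-correction [5], simulation of computation by Horn rules [13], and concatenated codes for deletions [16]. Cascading repairs controlled by marker vertices also appear in [12, 19].

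## 2. Proof of Theorem 1

Assume $\varepsilon\le1/2$. *Elementary* means bounded by a tower of exponentials whose height depends only on $k$. Constants in $O(\cdot)$ depend only on $k$. By Erdős and Rado [7], $k$-uniform Ramsey numbers are elementary in the clique size and the number of colours.

We work with a measurable colouring $\rho$ of the $k$-subsets of $[0,1)$. We shall find $\rho'$ and $\gamma\ge1/A_\kappa(C(h+1/\varepsilon))$ such that:

$(\ast)$ The colourings differ on a random $k$-set with probability $O(\varepsilon)$. Each pattern on $w\le h$ vertices occurring in $\rho'$ is induced in $\rho$ by a random $w$-set with probability at least $\gamma$.

This suffices. View a colouring of $\binom{[n]}k$ as a step function on $n$ equal cells, arbitrary on sets meeting a cell twice. Restrict $\rho'$ to one random point from each cell. The expected number of changes is $O(\varepsilon n^k)$, and each resulting pattern has at least $(\gamma-h^2/n)n^w/w!$ copies in the original. If $n<2h^2/\gamma$, make no changes and use $1\ge(\gamma/2h^2)^hn^w$. Finally, rescale $\varepsilon$ and increase $C$.

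### 2.1 Templates

Split $[0,1)$ into equal intervals $I_1,\dots,I_M$, where $M\ge1/\varepsilon$. For a map $\iota:W\to[M]$, an *$\iota$-sample* consists of independent uniform positions $x_w\in I_{\iota(w)}$ and independent uniform seeds $u_s\in[0,1]$ for $\emptyset\ne s\subseteq W$.

A *local rule* gives each $e\subseteq W$ with $1\le|e|\le k$ one of $Q$ values $L_e$. This value is a fixed measurable function of the positions in $e$, listed increasingly, and of the correspondingly listed seeds of subsets of $e$.

A *template* $T$ assigns a value to each multiset of between $1$ and $k$ elements of $[M]$. It is *$\delta_0$-popular* if, whenever $|W|\le h$, every $\iota$-sample satisfies
$$\Pr\big(L_e=T(\iota(e))\text{ for all }e\big)\ge\delta_0.$$

**Lemma 4.** There is $\delta_0=\delta_0(M,Q,h)$, with $1/\delta_0$ elementary, such that with probability at least $1-\varepsilon$ the values of $L$ on an $\mathrm{id}_{[M]}$-sample extend to a $\delta_0$-popular template. If $k=2$ and $L$ does not use the seeds of pairs, we may take $\delta_0=M^{-K}$ with $K$ elementary in $Q$ and $h$.

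*Proof.* There are at most $N=Q^{(M+1)^k}$ templates and at most $N$ outcomes on the sample. With probability at least $1-\varepsilon$, the observed outcome has probability at least $\varepsilon/N$. Fix such an outcome.

Replace the vertices, one at a time, by $R$ copies. Given the positions and seeds not involving the vertex being copied, its copies behave independently and identically. By Jensen's inequality, all transversals of $[M]\times[R]$ show the fixed outcome with probability at least $(\varepsilon/N)^{R^M}$.

On this event, number the points of each interval increasingly. Colour each $S\in\binom{[R]}k$ by the values of $L$ on $[M]\times S$. For an elementary $R$ there is a homogeneous set of size $hM+k$. In $I_i$, retain the points numbered by the $i$-th group of $h$ consecutive elements of this set. On the retained points, $L_e$ depends only on $\iota(e)$. There are at most $R^{hM}N$ choices of retained points and template, so $\delta_0=(\varepsilon/N)^{R^M}/(R^{hM}N)$ works.

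For the second assertion, regard $L$ as a colouring of points and pairs from the spaces $\Omega_i=I_i\times[0,1]$. Let $R_0$ be the $Q$-colour Ramsey number of the $h$-clique. Choose $\theta=M^{-K'}$, with $K'$ elementary in $Q,h$, so that
$$Q\binom{R_0}h\theta<1,\qquad \big(M+(M+1)^hQ^{h^2}\big)\theta\le\varepsilon .$$
For $c=Q,\dots,0$ define $K_c=h+1+h\sum_{c<c'\le Q}K_{c'}^{2h}$.

Call a set $X\subseteq\Omega_i$ of positive measure *$c$-rich* if the following holds for all $1\le u\le K_c^{2h}$ and all $Y\subseteq X$ of relative measure at least $\theta^u$. With probability at least $\theta^{uK_c}$, $h$ random points of $X$ lie in $Y$ and form a clique of colour $c$.

Every $X_0$ of positive measure contains a rich set of relative measure at least $\theta^{K_0}$. To see this, for $c=1,2,\dots$ let $X_c\subseteq X_{c-1}$ witness that $X_{c-1}$ is not $c$-rich, with exponent $u_c$. If we reached $X_Q$, then for every $c$ the density of $c$-cliques in $X_Q$ would be at most
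$$\theta^{\,u_cK_c-hu_c-h\sum_{c'>c}K_{c'}^{2h}}\le\theta .$$
This contradicts Ramsey's theorem. Hence all but measure $\theta$ of $\Omega_i$ can be partitioned into rich pieces of measure at least $\theta^{K_0+1}$.

With probability at least $1-\varepsilon$, two things hold. First, the $i$-th sample point lies in a piece $X_i$, say $c_i$-rich, for every $i$. Second, for every $S\subseteq[M]$ with $|S|\le h$, the outcome on $S$ has probability at least $\theta$ in $\prod_{i\in S}X_i$. Extend the outcome by $T(\{i,i\})=c_i$.

Fix $S$ and replace its points by $h$ points each, in increasing order of $K_{c_i}$. Suppose that, just before treating $i$, the configuration agrees with $T$ with probability at least $\theta^u$. With probability at least $\theta^{u+1}$ over the other points, the admissible points of $X_i$ have relative measure at least $\theta^{u+1}$. By richness, the new probability is at least
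$$\theta^{(u+1)(K_{c_i}+1)}\ge\theta^{uK_{c_i}^2}.$$
Richness applies because our ordering ensures $u\le K_{c_i}^{2h-2}$. Multiplying the final probability by $\theta^{(K_0+1)h^2}$, for landing in the pieces, proves the claim. ∎

### 2.2 A random model

A *complex* $\alpha$ consists of $M$ and colourings $\alpha_j$ of the $j$-sets by finite alphabets $\Sigma_j$, for $1\le j\le k$, with $\alpha_k=\rho$. The *type* $\alpha[e]$ lists the interval indices of the points of $e$ and the colours of its subsets, according to their order. The *coarse boundary* $\alpha[\partial e]$ omits the colour of $e$ itself.

We shall choose a multiple $M'$ of $M$ and finer colourings $\beta_j(e)=(\alpha[e],\text{an auxiliary symbol})$. For $|e|=j\ge2$, the *fine boundary* $\beta[\partial e]$ lists the $\beta_{j-1}$-colours of the faces of $e$. For $j=1$, it records which of $M'$ equal intervals contains $e$. In both cases it determines $\alpha[\partial e]$.

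Let $P(\cdot\mid b)$ be the law of $\beta_j(e)$ given $\beta[\partial e]=b$. If $b$ has probability zero, use any colour whose type is consistent with $b$. The *model* on $w$ points samples uniform positions. It then colours the subsets in order of size, independently according to $P$, given their previously generated boundaries.

**Lemma 5.** Given $\gamma>0$, take $M'=M\lceil kh^2/\gamma\rceil$. We can choose the $\beta_j$, with numbers of colours elementary in $M,h,1/\gamma$ and the $|\Sigma_i|$, so that the following holds. For all $j\le k$ and $j\le w\le h$, the array of $\beta_j$-colours on a random $w$-set is within total variation distance $\gamma$ of that in the model.

*Proof.* Set $\beta_k(e)=\alpha[e]$. Suppose $\beta_j$ has $q$ colours and $j\ge2$. Put $\gamma'=\gamma/(k\,h!\,h^jq^{h^j})$ and start with $\beta_{j-1}=\alpha[\cdot]$.

Suppose that, for some colour $\sigma$, the function $1_{\beta_j(e)=\sigma}-P(\sigma\mid\beta[\partial e])$ has inner product exceeding $\gamma'$ in absolute value with a product of $j$ indicators, one for each face. Then refine $\beta_{j-1}$ by these indicators. This raises $\sum_\sigma\mathbb E\,P(\sigma\mid\beta[\partial e])^2\le1$ by at least $\gamma'^2$. So the process stops within $\gamma'^{-2}$ steps, each multiplying the number of colours by at most $2^j$. By multilinearity, the final bound also holds for products of $[0,1]$-valued functions of the faces.

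The probability of an array $(\sigma_e)$ is $w!\int_{x_1<\dots<x_w}\prod_e1_{\beta_j(x_e)=\sigma_e}$. Replace the factors by $P(\sigma_e\mid\beta[\partial x_e])$ one at a time. Once the points outside $e$ are fixed, every other factor, and every order constraint involving an outside point, is a function of a face of $e$. So each replacement costs at most $h!\gamma'$.

Thus the true array at level $j$ is within $\gamma/k$ of the array generated from the true level $j-1$. At level $1$ the model is exact when the fine intervals are distinct, so the error is at most $h^2/M'\le\gamma/k$. Summing the errors proves the lemma. ∎

### 2.3 The repair

Let $p(\cdot\mid b)$ be the law of the $\alpha_j$-colour under $P(\cdot\mid b)$. Let $\bar p(\cdot\mid b)$ be the law of $\alpha_j(e)$ given only the coarse boundary determined by $b$, fixed arbitrarily for null coarse boundaries. For a random $j$-set $e$, put
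$$g_j=H(\alpha_j(e)\mid\alpha[\partial e])-H(\alpha_j(e)\mid\beta[\partial e])=\mathbb E\,D(p\,\|\,\bar p).$$
Here $H$ is entropy and $D$ is relative entropy, with natural logarithms. Put $\eta=\varepsilon/\max_j|\Sigma_j|$.

An *assignment* on $W$ is a family $a=(a_s)$ with $a_s\in\Sigma_{|s|}$ for $s\subseteq W$, $1\le|s|\le k$. Given a sample and an assignment, define colours $b_e(a)$ in order of size. Use the seed $u_e$ to draw from $P(\cdot\mid b_{\partial e}(a))$ conditioned on the $\alpha$-colour being $a_e$. If this event is null, take any consistent colour with that $\alpha$-colour.

Define a local rule by letting $L_e$ be the function
$$(a_s)_{s\subsetneq e}\longmapsto\{\sigma:\ p(\sigma\mid b_{\partial e}(a))\ge\eta\}.$$
These lists are nonempty, and $L_e$ does not use $u_e$. The number $Q$ of such functions is elementary in the $|\Sigma_j|$ and does not depend on $M$ or $\beta$. We may therefore first take $\delta_0$ from Lemma 4, and then apply Lemma 5 with
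$$\gamma=\tfrac12\eta^{2^h}M^{-h}\delta_0\le\varepsilon .$$

**Lemma 6.** If $g_k\le\varepsilon$ and $g_j\le\varepsilon^2$ for all $j<k$, then some $\rho'$ satisfies $(\ast)$ with this $\gamma$.

*Proof.* A type $(\iota,a)$ *obeys* $T$ if each $a_e$ belongs to the list that $T(\iota(e))$ assigns to $(a_s)_{s\subsetneq e}$.

Suppose $T$ is $\delta_0$-popular and a type on $w$ points obeys it, where $k\le w\le h$. In the model, the sorted positions have interval indices $\iota$ with probability at least $M^{-h}$. Given this, the model generates $a$ with probability
$$\mathbb E\prod_e p(a_e\mid b_{\partial e}(a))\ge\eta^{2^h}\delta_0 .$$
By Lemma 5, this type has true probability at least $\gamma$.

We next find a popular template that most $k$-sets obey. On $k$ random points, the model can be run by drawing each $a_s$ from $p(\cdot\mid b_{\partial s})$ and setting $b_s=b_s(a)$. Consider also the *coarse experiment*, which uses $\bar p$ in place of $p$.

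For a proper subset $s$, Pinsker's inequality and Lemma 5 bound the model expectation of the distance between $p$ and $\bar p$ by $\sqrt{g_{|s|}}+\gamma\le2\varepsilon$. So the two experiments can be coupled to agree on all proper subsets, except with probability $O(\varepsilon)$. In particular, the type produced by the coarse experiment is within $O(\varepsilon)$ in law of the true type of a $k$-set.

In the model, $a_s$ falls outside its list with probability at most $\varepsilon$. For the top colour in the coarse experiment, let $S_b=\{\sigma:p(\sigma\mid b)<\eta\}$. Since $\|\sqrt p-\sqrt{\bar p}\|_2^2\le D(p\,\|\,\bar p)$,
$$\bar p(S_b\mid b)\le2p(S_b\mid b)+2D(p\,\|\,\bar p).$$
The true expectation of the left side is thus at most $4\varepsilon$. By Lemma 5 and the coupling, its expectation in the coarse experiment is $O(\varepsilon)$. So in that experiment all colours lie in their lists with probability $1-O(\varepsilon)$.

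The map $\iota$ is injective except with probability $k^2/M=O(\varepsilon)$. Given an injective $\iota$, the assignment in the coarse experiment is independent of the positions and seeds. We may therefore take these from an independent $\mathrm{id}_{[M]}$-sample. Averaging over that sample and using Lemma 4 gives a popular $T$ that a true random $k$-set obeys with probability $1-O(\varepsilon)$.

Now repair $\alpha_1,\dots,\alpha_k$ in turn. Keep a colour if it lies in the list that $T$ assigns to the already repaired boundary. Otherwise use the first colour of that list. Sets obeying $T$ are unchanged, and after the repair every type obeys $T$. The repaired $\alpha_k$ is the required $\rho'$. ∎

### 2.4 The iteration

Start with $M=\lceil1/\varepsilon\rceil$ and constant $\alpha_j$ for $j<k$. If some $g_j$ is too large for Lemma 6, make a *$j$-move*: replace $\alpha_{j-1}$ by $\beta_{j-1}$, or $M$ by $M'$ if $j=1$. This lowers $H(\alpha_j(e)\mid\alpha[\partial e])$ by at least $g_j$. It changes no $\alpha_i$ with $i\ge j$ and raises none of their conditional entropies.

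Let $m=\max(h,M,|\Sigma_1|,\dots,|\Sigma_k|)$. Call a function *$r$-bounded* if it is at most a fixed iterate of $A_r$. If $f$ is $r$-bounded, then applying $f$ to $m$ a total of $O(m^3)$ times gives an $(r+1)$-bounded function of $m$.

One move increases $m$ by a $1$-bounded function. A run of moves with indices at most $j<k$ contains at most $\varepsilon^{-2}\ln|\Sigma_j|\le m^3$ moves of index $j$. By induction, such a run increases $m$ by a $(j+1)$-bounded function. There are at most $\varepsilon^{-1}\ln|\Sigma|$ moves of index $k$ in total. So the process stops with $m$ and $1/\gamma$ at most $A_{k+1}(C(h+1/\varepsilon))$.

For $k=2$, the second part of Lemma 4 shows that a $1$-move replaces $M$ by at most $M^K$, with $K$ elementary in $h,1/\varepsilon,|\Sigma_1|,|\Sigma|$. This exponent is fixed throughout a run of $1$-moves, so the whole run is $1$-bounded. The final bound is then $A_2(C(h+1/\varepsilon))$. This proves Theorem 1. ∎

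## 3. Proof of Theorem 2

Notation from Section 2 is no longer in force.

**Proposition 7.** For each $k\ge2$ there are $c>0$, a finite relational signature of arity at most $k$, and a finite set $\Phi$ of universal sentences, which may use the order, with the following property. For every large prime $p$ there are arbitrarily large structures $\mathfrak A$, on an ordered set $V$ partitioned into at least $A_\kappa(p)$ equal classes, such that:

1. Every tuple violating $\Phi$ in $\mathfrak A$ contains two distinct vertices of one class.
2. Let $\mathfrak M$ be a structure on $V_0\subseteq V$, with $|V_0|\ge(1-c)|V|$. If for each $r\le k$ it differs from $\mathfrak A$ on at most $(c/p)|V|^r$ tuples of $V_0^r$, then $\mathfrak M$ violates $\Phi$.

To deduce Theorem 2, colour each $k$-set by the isomorphism type of its ordered substructure. Let $h\ge2k$ bound the number of variables in each sentence. Let $\mathcal F$ consist of the $h$-vertex patterns that do not come from models of $\Phi$. By (1), there are at most $n^h/A_\kappa(p)$ copies of these, where $n=|V|$.

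An $\mathcal F$-free colouring comes from a model of $\Phi$, because any two $k$-sets lie in a common $h$-set. Changing $\varepsilon n^k$ colours changes $O_k(\varepsilon n^r+n^{r-1})$ tuples of length $r$. Taking $p$ to be about a small constant times $1/\varepsilon$ gives Theorem 2.

The plan for Proposition 7 is as follows. Each vertex has labels from a rapidly growing sequence of fields. Equality at the first level is dense enough to survive a small edit. The sentences then force a repaired structure to retain equality at every later level. One final sentence forbids equality at the last level.

Constants are chosen in the order $q,N,\eta,\beta,c$, and then $p$ is taken large.

### 3.1 The vertices

Set $p_1=p$, $\ell_t=\lfloor\sqrt{\log_2p_t}\rfloor$ and $m_t=\lfloor\sqrt{\ell_t}\rfloor$. Let $p_{t+1}$ be a prime with exactly $2^{\lfloor\ell_t/3\rfloor}$ binary digits. For large $p$ we have $m_{t+1}\ge2^{m_t}$ and $\prod_{i<t}p_i^N\le p_t$. Hence $p_t\ge m_t\ge A_2(t)$, and $\sum_t1/m_t$ is as small as we wish. Write $F_t=\mathbb F_{p_t}=\{0,\dots,p_t-1\}$.

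Build a rooted tree from left to right, with all leaves at depth $1$ if $k=2$ and at depth $k$ if $k\ge3$. Number the leaves $1,\dots,T-1$. The *level* $t(u)$ of a node is the number of its first leaf, and $t^+(u)$ is one more than the number of its last leaf. The root has $p$ children, and every other internal node has $m_{t(u)}$. Number children from $0$, and identify a node with its path $(j_0,\dots,j_{i-1})$.

For $k=2$ we have $T=p+1$. For $k\ge3$, induction shows that a non-root node at height $i\ge1$ has $t^+(u)\ge A_{i+1}(t(u))$, so $T\ge A_{k+1}(p)$. In both cases $p_T\ge A_\kappa(p)$.

Let
$$V=\prod_{t=1}^T(F_t^N\times Z_t)\times[n_0],$$
with the lexicographic order and uniform measure $\mu$. Here $n_0$ is arbitrary. The sets $Z_t$ are singletons unless specified in §3.6.

The $F_t^N$-coordinate of $v$ is its *label* $x_t(v)$. Write it as $(\xi_1,\xi_2,\xi_3;a_1,e_1,\dots,a_q,e_q)$, with $a_b\in F_t^{11q}$ and $e_b\in F_t$. This defines $N$. Call the part after the semicolon the *tail*.

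Let $\mathcal P$ consist of the $N$ coordinate functions and the polynomials $\xi_3+1$, $\xi_3+\xi_1$ and $\xi_3+\xi_1\xi_2$. Write $X=\xi_1$ and $P_t(v)=P(x_t(v))$. The classes in Proposition 7 are the level sets of $X_T$. Define
$$\pi_t^b(v,z)=\langle a_b(v),a_b(z)\rangle+e_b(v)+e_b(z),\qquad \pi_t=(\pi_t^b)_{b\le q},\qquad\pi=(\pi_t)_{t\le T},$$
using the labels at level $t$. For fixed $v$, the value $\pi(v,z)$ is uniform. For $d\in F_t^q$ and any function $f$ of the tail at level $t$,
$$\big\|\mathbb E_z[f(z)\mid\pi_t(v,z)=d]-\mathbb Ef\big\|_{L^2(v)}\le p_t^{-9q/2}\|f\|_2.\tag{3.1}$$
Indeed, expand $p_t^q1_{\pi_t=d}$ in its $p_t^q$ characters. Each nontrivial character gives an operator of norm at most $p_t^{-11q/2}$.

The *fibres* of $v$ are the sets $Y_{t,P}(v)=\{z:X_t(z)=P_t(v)\}$.

**Lemma 8.** For every $0<\eta<1/40$ there is $\beta>0$ such that the following holds for large $p$. To each $B\subseteq V$ with $\mu(B)\le\beta$ we can assign a set $U=U(B)\subseteq V\setminus B$, which shrinks as $B$ grows, with $\mu(U)\ge1-\eta$. For every $v\in U$, the set $U$ has relative measure at least $1-\eta$ in

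- (a) every fibre of $v$;
- (b) every set $\{z\in Y:\pi(v,z)=d\}$, where $Y=V$ or $Y=Y_{t,P}(v)$ with $t\le p+1$.

*Proof.* Call $y\in F_t$ *weak* if $\mu(B\mid X_t=y)>\eta/4$, and let $w_t$ be the proportion of weak values. The $X_t$ are independent, so Bessel's inequality gives $\sum_t\operatorname{Var}\mathbb E[1_B\mid X_t]\le\beta$. For $\beta\le\eta/8$, Chebyshev's inequality then gives $\sum_tw_t\le64\beta/\eta^2$.

Let $B_1$ consist of $B$ and all $v$ for which some $P_t(v)$ is weak. Given $X_t$, every $P_{t'}$ other than $X_t$ itself is uniform. So, for small $\beta$, the set $B_1$ has relative measure at most $\eta/2$ in $V$ and in every fibre of a vertex outside $B_1$. Let $U$ consist of those $v\notin B_1$ for which $B_1$ has relative measure at most $3\eta/4$ in every set (b). This set shrinks as $B$ grows.

Call $v$ *$i$-exceptional* if
$$\mu(B_1\mid Y,\tau,\pi_i(v,\cdot)=d)>\mu(B_1\mid Y,\tau)+1/p_i$$
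for some $Y$ allowed in (b), some value $\tau$ of $(x_1,\dots,x_{i-1})$ occurring in $Y$, and some $d\in F_i^q$.

Fix all labels of $v$ except $x_i(v)$. At most $p_i^2$ sets $Y$ and $p_i$ values $\tau$ can arise. By (3.1) and Chebyshev's inequality, $v$ is $i$-exceptional with probability at most $p_i^{3+q}p_i^{2-9q}\le p_i^{-q-2}$. The set $V$ and all sets in (a) and (b) are products over the levels, with $i$-th factor of density at least $p_i^{-q-1}$. So the $i$-exceptional vertices have relative measure at most $1/p_i$ in each of them.

Suppose $v\notin B_1$ is not exceptional for any $i$. Imposing the conditions $\pi_i(v,\cdot)=d_i$ for $i=1,2,\dots$ raises the relative measure of $B_1$ by at most $\sum_i1/p_i\le\eta/4$. Hence $v\in U$. So $V\setminus U$ is covered by $B_1$ and the exceptional vertices, and the lemma follows. ∎

**Lemma 9.** Let $v,w\in U$ satisfy $P_t(v)=Q_t(w)$, where $t\le p+1$. For every $d$ there are $z_1,z_2,z\in U\cap Y_{t,P}(v)$ such that $\pi=d$ on each of $(v,z_1)$, $(z_1,z)$, $(w,z_2)$ and $(z_2,z)$.

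*Proof.* Starting from $v$, twice move to a uniform vertex of the fibre whose $\pi$-value with the current vertex is $d$. Both steps land in $U$ with probability at least $1-2\eta$.

After one step, the density of the tail at level $i$ has $L^2$-norm $p_i^{q/2}$. By (3.1) and the symmetry of $\pi$, the endpoint is within total variation distance $\sum_i1/p_i$ of uniform on the fibre. So more than half of the fibre is reachable from $v$ inside $U$. The same holds for $w$, and the two reachable sets intersect. ∎

### 3.2 Equations

Suppose for a contradiction that $\mathfrak M$ is as in Proposition 7(2) and satisfies $\Phi$. We describe $\mathfrak A$ and $\Phi$ as we go; neither depends on $\mathfrak M$.

Call a $k$-tuple *bad* if it lies in $V_0^k$ and the two structures differ on it. A $(k-1)$-tuple is bad if more than a proportion $\eta/p$ of its one-vertex extensions are bad. A shorter tuple is bad if more than a proportion $\eta$ are.

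Let $B_0$ consist of $V\setminus V_0$, the bad vertices, and all $v$ for which the structures differ on more than $\eta|V|/p$ pairs $(v,z)$. By Markov's inequality, $\mu(B_0)\le\beta/2$ for small $c$. From now on $U=U(B)$. Initially $B=B_0$, and $B$ grows only in §3.6.

A *formula* means an existentially quantified conjunction of atoms. It is *sound* for a statement if it implies that statement in $\mathfrak A$. It is *complete* if it holds in $\mathfrak M$ whenever the statement is true and its arguments lie in $U$.

An *equation at level $t$* equates two expressions of the forms $0$, $X_t(z)$, $\pi_t^b(v,z)$ or $\pi_t^b(v,z)+1$, in any vertex variables.

**Lemma 10.** Let $\eta$ be small in terms of $q$. From formulas $\mathrm{Eq}_{PQ}(v,w)$ for the statements $P_t(v)=Q_t(w)$, one can build a formula for each equation at level $t$, in a way independent of $t$. It is sound if they are sound, and complete if they are complete.

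*Proof.* Add $1$ to both sides. Each side is now a nonempty sum of terms $1$, $a$ or $aa'$, where $a,a'$ are label coordinates of the given vertices. Introduce unknowns for the partial sums of the two sides, starting from a common unknown $s_0$ and ending at another common unknown. Using three new unknowns, replace each step $s'=s+aa'$ by
$$\xi'=\xi+a',\qquad s''=s+a\xi',\qquad s''=s'+a\xi.$$
The equation holds exactly when this system is solvable. Each constraint has the form $s'=s+1$, $s'=s+a$ or $s'=s+a\xi$.

For each constraint take a new vertex $z$, whose first three coordinates are intended to be $(a,\xi,s)$. Its left side is then the value at $z$ of a member of $\mathcal P$. Using $\mathrm{Eq}$, assert that $X_t(z)=a$ when $a$ occurs, and that all occurrences of each unknown agree. This is sound.

If the equation is true, choose $s_0$ and the unknowns $\xi$ independently and uniformly. This determines a solution. Fill in an unused $\xi$ at random, and an unused $a$ by $X_t$ of any vertex of $U$. In every constraint the pair $(\xi,s)$ is then uniform. By Lemma 8(a), a suitable $z\in U$ exists with probability at least $1-\eta$. There are $O(q)$ constraints, so a union bound proves completeness. ∎

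### 3.3 Tables and rules

We write $\Phi$ in a more convenient language and then translate it.

**Tables.** A *table of depth $i$* is a relation $R_u(\bar v;\bar d)$ for each node $u$ of depth $i$. It has between $1$ and $k-1$ vertex arguments, and some numerical arguments. Each numerical argument has a declared depth $a\le i$ and ranges over $F_{t(u|a)}$, where $u|a$ is the ancestor of depth $a$. The path entry $j_a$ also counts as a number of depth $a$.

The list $(j_0,\dots,j_{i-1},\bar d)$ is the *address*, and has length at most $q$. A pair $(v,z)$ *points to* it if, for every $b$, its $b$-th entry equals $\pi^b_{t(u|a)}(v,z)$, where $a$ is that entry's depth. Reading from left to right shows that a pair points to at most one address of a given table.

We store the table in $\mathfrak A$ as a relation $R(\bar v,z)$, which holds when $(v_1,z)$ points to an address with $R_u(\bar v;\bar d)$ true. An entry with vertex arguments in $U$ is *present* if $R(\bar v,z)$ holds in $\mathfrak M$ for all $z\in U$ such that $(v_1,z)$ points to its address. Such $z$ exist by Lemma 8(b).

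**Rules.** A *rule of depth $i$* is an implication quantified over nodes $u$ of depth $i$, vertices and numbers. Its premises may be:

- table entries at $u$ or its ancestors;
- equalities $P_t(v)=Q_t(w)$ and equations at the levels of these nodes, where a number may replace a $\pi$-value;
- plain atoms, including order relations and $\ne$.

Its conclusion is such a table entry, a plain atom, or "false".

**Translation.** Represent a number of depth $a$ by two vertex variables, as $\pi^1_{t(u|a)}(y,y')$. Replace each table entry by $R(\bar v,z)$ with a fresh $z$, and add as premises the equations saying that $(v_1,z)$ points to its address.

Equations are translated by Lemma 10, using the formulas $\mathrm{Eq}$ below. These are defined recursively in the depth, and take the pairs representing the path as parameters. For binary symbols $R_P$, the *$R$-bridge* from $(P,v)$ to $(Q,w)$ is
$$\exists z_1,z_2,z:\quad R_P(v,z_1)\wedge R_X(z_1,z)\wedge R_Q(w,z_2)\wedge R_X(z_2,z).$$

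- **The root.** Let $E^*_P(v,z)$ mean $P_1(v)=X_1(z)$. Use $\exists z\,(E_P^*(v,z)\wedge E_Q^*(w,z))$.
- **The leaf $j$, when $k=2$.** Let $E_P(v,z)$ mean $P_t(v)=X_t(z)$, where $t=\pi_1^1(v,z)+1\in[p]$. Use the $E$-bridge, with the equation $\pi^1_1=j$ on each of its four pairs.
- **The child $uj$, when $k\ge3$.** Use the translation of a table entry $E_{PQ,u}(v,w;j)$. This table says that $uj$ is a node and $P_{t(uj)}(v)=Q_{t(uj)}(w)$.

Finally, add a premise $\mathrm{Eq}_{XX}(y,y')$ with fresh variables at each depth up to $i$. In $\mathfrak A$ this guarantees that the path is a node. Existential quantifiers in premises become universal quantifiers of the sentence.

Call a node *ready* if its $\mathrm{Eq}$ formulas and those of its ancestors are complete, for all pairs in $U$ representing the path. The root is ready, by Lemma 8(a), the definition of $B_0$ and the inequality $(1-\eta)/p>2\eta/p$. All the $\mathrm{Eq}$ formulas are sound, by induction on depth. Lemmas 8(b) and 10 now give the two properties we need:

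- A rule that is true for the intended tables translates to a sentence true in $\mathfrak A$.
- At a ready node, rules can be applied in $\mathfrak M$ to vertices of $U$. If the table premises are present, the equalities and equations are true, and the plain premises hold in $\mathfrak M$, then the conclusion is present, or holds in $\mathfrak M$.

Readiness and presence persist when $U$ shrinks. The set $\Phi$ consists of the translations of the rules below. All are true in $\mathfrak A$ except the one called the *final rule*.

**Lemma 11.** Consider a Boolean function of $p_t$, of a fixed number of elements of $F_t$, and of a fixed number of bit strings of length $p_t$, computable in time polynomial in $p_t$. Each string is given by two tables, "bit $d$ is $0$" and "bit $d$ is $1$". There are finitely many true rules such that, at a ready node of level $t$, whenever the bits of some strings are present, so is an entry recording the value of the function on those strings. The auxiliary tables use only the vertex arguments of the strings, or one dummy vertex.

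*Proof.* The usual recursions generate addition and multiplication tables from $0$ and $d\mapsto d+1$. Derive $d\ne0$ from $de=1$. The order on $F_t$ is the transitive closure of $d+1=d'\ne0$.

Take a one-tape machine with running time less than $p_t^C$, and index times and cells by $C$-tuples of numbers. For each possible cell content, including the state if the head is there, use a table saying that a given cell has this content at a given time on the given inputs. Rules write the initial row, derive each cell from its three predecessors, and read off the answer. ∎

Every algorithm below has an absolutely bounded number of numerical inputs, and running time $O_N(p_t^C)$ for an absolute $C$. Since $p$ is chosen last, $q$ can be fixed in terms of $k$ alone.

### 3.4 Messages

We use an erasure code at each level $t$. Put $\ell=\ell_t$, and let $\mathbb K$ be a field of characteristic $2$ with $4\ell\le|\mathbb K|<8\ell$. Regard a message of $2^\ell$ bits as the values on $\{0,1\}^\ell$ of a multilinear polynomial $f$ over $\mathbb K$. Its codeword consists of the bits $\operatorname{Tr}(af(\omega))$, for $(\omega,a)\in\mathbb K^\ell\times\mathbb K$.

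There are $L=|\mathbb K|^{\ell+1}\le p_t$ positions. Each is a linear functional of the message over $\mathbb F_2$, and the message bits are among them.

*If more than $7/8$ of the positions are known, all can be recovered by repeatedly taking a position whose functional is the sum of two known ones.* Indeed, for more than $3/4$ of the points $\omega$, more than half of the values $a$ are known. Addition then gives all $a$ at those points. Two fully known points on an axis-parallel line give the whole line, since $f$ is affine on it.

It remains to see that a subset of $\mathbb K^\ell$ of density greater than $\ell/|\mathbb K|$, closed under this line operation, is everything. Two of its parallel coordinate hyperplanes have density greater than $(\ell-1)/|\mathbb K|$. They are full by induction, and the lines between them give the rest.

Let $y_t(v)$ be the concatenation of the fixed-width binary expansions of the $P_t(v)$, for $P\in\mathcal P$. Each node $u$ of depth $1\le i\le k-1$ has a *message* $M_u(\bar v)$ for every $\bar v\in V^{k-i}$. Its *data bit* $\Delta_u(\bar v,z)$ is the bit of the codeword in position $X_{t(u)}(z)\bmod L$. The messages, padded with zeros, are as follows.

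- If $k=2$, then $M_u(v)=y_{t(u)+1}(v)$.
- If $k\ge3$ and $i=k-1$, then $M_u(v)$ lists the *letters* of $v$ at the children of $u$. These have $\ell_{t(u)}$ bits each and are defined in §3.6.
- If $i<k-1$, then $M_u(\bar v)$ lists the data bits $\Delta_{uj}(\bar v)$ of the children.

The structure $\mathfrak A$ has $k$-ary relations $D_0,D_1$, where $D_\sigma(\bar v,z)$ means $\Delta_j(\bar v,z)=\sigma$ for the depth-one node $j=\pi_1^1(v_1,z)$.

Each of these nodes has tables for its codeword and message. One rule copies a data bit into the codeword table. At depth $1$ it reads $D_\sigma$ under the condition $\pi_1^1(v_1,z)=j_0$; at greater depth it reads the parent's message. Further rules add two known positions and extract the message. Lemma 11 supplies the required relations between positions.

**Lemma 12.** If such a node $u$ is ready and $\bar v\in U^{k-i}$ is not bad, then all bits of $M_u(\bar v)$ are present.

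*Proof.* Induct on $i$. Choose $z$ uniformly, conditioned on $\pi_1^1(v_1,z)=j_0$ if $i=1$. With probability at least $1-2\eta$, we have $z\in U$ and $(\bar v,z)$ is not bad. For such $z$ the data bit is copied, using the induction hypothesis if $i>1$.

The value $X_{t(u)}(z)$ is uniform, so each position has probability at least $1/(2L)$. At most a proportion $4\eta<1/8$ of the positions are missed, and the decoding rules recover them. ∎

### 3.5 The case $k=2$

For a pair $(v,w)$, let $t=\pi_1^1(v,w)+1\in[p]$ and $d=\pi_t^2(v,w)$. Let the binary relation $S_P(v,w)$ say that the lowest $d$ binary digits of $P_{t+1}(v)$ and $X_{t+1}(w)$ agree.

At the leaf $j$, of level $t=j+1$, write $\mathrm{Br}_P(v,w;d)$ for the $S$-bridge from $(P,v)$ to $(X,w)$ with $\pi_1^1=j$ and $\pi_t^2=d$ on all four pairs. Rule 1 below is at the root, and the others are at the leaves.

1. If $P_1(v)=X_1(w)$ and $\pi_1^1(v,w)=0$, then $E_P(v,w)$.
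2. If $\pi_1^1(v,w)=j$ and $\pi_t^2(v,w)=0$, then $S_P(v,w)$.
3. If $\pi_1^1(v,w)=j$, $\pi_t^2(v,w)=d+1$, $\mathrm{Br}_P(v,w;d)$, and digit $d$ of $P_{t+1}(v)$ and of $X_{t+1}(w)$ both equal $\sigma$, then $S_P(v,w)$.
4. If $\mathrm{Br}_P(v,w;p_t-1)$, $j<p-1$ and $\pi_1^1(v,w)=j+1$, then $E_P(v,w)$.
5. (Final rule.) If $\mathrm{Br}_X(v,w;p_t-1)$, $j=p-1$ and $v\ne w$, then false.

In rule 3, digits are numbered from $0$ and read from the message tables; digits beyond the fixed width are zero. Since $p_{t+1}<2^{p_t-1}$, rules 1–4 are true in $\mathfrak A$, and the premises of rule 5 imply $X_T(v)=X_T(w)$. This gives Proposition 7(1).

Rule 1 and Lemma 9 make leaf $0$ ready. Suppose leaf $j$ is ready. By Lemma 12, its messages are present throughout $U$. Induction on $\pi_t^2(v,w)$, using rules 2 and 3 and Lemma 9, shows that $S_P(v,w)$ holds in $\mathfrak M$ whenever $v,w\in U$, $\pi_1^1(v,w)=j$ and $P_{t+1}(v)=X_{t+1}(w)$. Rule 4 and Lemma 9 then make the next leaf ready.

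By Lemma 8(a), there are distinct $v,w\in U$ with $X_T(v)=X_T(w)$. At the last leaf they violate rule 5. This proves Proposition 7 for $k=2$.

### 3.6 The case $k\ge3$

Here the order lets us recover a long label from a short letter.

**Letters.** Consider a leaf of level $t$ whose parent has level $t'$. Put $\ell=\ell_t$, $\lambda=\ell_{t'}\le\ell$ and $\nu=2^{\lfloor\ell/2\rfloor}$. Let $r$ be the largest prime below $2^\ell$.

For words of length $\ell$ over $\{0,1\}^\lambda$, say that $W$ *fits* $W'$ if there are $S\subseteq[\ell]$ with $|S|\ge6\ell/\lambda$ and a non-decreasing $\phi:S\to[\ell]$ such that $W_o=W'_{\phi(o)}$ for all $o\in S$. There are at most $8^\ell$ pairs $(S,\phi)$. So at most a proportion $8^\ell2^{-6\ell}=8^{-\ell}$ of all words fit a given word.

Every nonempty set of words therefore contains one related, in either direction, to at most $2\cdot8^{-\ell}2^{\lambda\ell}$ of the others. Greedy selection gives at least $8^\ell/3\ge r^2$ words, none fitting another, in time polynomial in $2^{\lambda\ell}\le p_t$. Name $r^2$ of them $W(s,s')$, for $s,s'\in\mathbb F_r$.

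Set $Z_{t+1}=[n_t]\times\mathbb F_r\times[\ell]$. A *block* is a maximal set of vertices agreeing in all coordinates up to and including this $[n_t]$-coordinate. Choose $n_t$ so that the number $K$ of blocks satisfies $2^{\nu-1}\le K\le2^\nu$. This is possible inductively, since $n_t=1$ would give $\log_2K=o(\nu)$.

The *record* of $v$ is $(g,s,o,y)$. Here $g\in\{0,\dots,2^\nu-1\}$ is the rank of its block, $(s,o)$ are its last two coordinates in $Z_{t+1}$, and $y$ is $y_{t+1}(v)$ padded to $\nu$ bits. Let $f_y\in\mathbb F_r[x]$ have coefficient vector $y$. The *letter* of $v$ is $W(s,f_y(s))_o$.

**Rules at a leaf.** First copy the letter from the parent's message into a string at the leaf, followed by $10\cdots0$ to mark its length. This uses Lemma 11 and a table identifying equal integers in $F_{t'}$ and $F_t$. That table is generated from $(0,0)$ by increasing both entries while the first is below $p_{t'}-1$.

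Two tables $G_0,G_1$ hold the bits of the record in $\mathfrak A$, padded to length $p_t$. We add one disjunctive rule,
$$G_0(v;d)\vee G_1(v;d),$$
translated with a separate fresh vertex for each entry. At a ready leaf it forces one of the two entries to be present. So for each $v\in U$ we can fix a string all of whose bits are present. Call it the *claimed record* $(\hat g,\hat s,\hat o,\hat y)(v)$.

Using Lemma 11 with two vertex arguments, which is allowed because $k\ge3$, add rules concluding "false" if any of these tests fails for $v\le w$:

- The claimed record of $v$ is well formed, and the letter of $v$ is $W(\hat s,f_{\hat y}(\hat s))_{\hat o}$.
- $(\hat g,\hat s,\hat o)(v)\le(\hat g,\hat s,\hat o)(w)$ lexicographically.
- If $\hat g(v)=\hat g(w)$, then $\hat y(v)=\hat y(w)$.

The true records pass these tests, so the rules hold in $\mathfrak A$.

**Lemma 13.** At a ready leaf, the set of $v\in U$ with $\hat y(v)\ne y(v)$ has measure at most $19/\lambda$.

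*Proof.* By Lemma 12 the true letters are present on $U$, so the claimed records pass all tests. Both $(g,s)$ and $(\hat g,\hat s)$ are non-decreasing along $U$. Hence $(g,\hat g)$ takes at most $K+2^\nu\le3K$ values, and $(g,s,\hat g,\hat s)$ takes at most $3Kr$ values.

Each quadruple determines $(s,f_y(s))$ and $(\hat s,f_{\hat y}(\hat s))$. Suppose these differ. Then the vertices with this quadruple have fewer than $6\ell/\lambda$ different offsets $o$. Otherwise, choosing one vertex for each offset, the map $o\mapsto\hat o$ would make one selected word fit another. Each value of $(g,s,o)$ has measure $1/(Kr\ell)$, so all such quadruples together account for measure at most $18/\lambda$.

Every remaining vertex has $f_y(s)=f_{\hat y}(s)$. For a pair $(g,\hat g)$ with $y\ne\hat y$, this holds for fewer than $\nu$ values of $s$. These pairs account for measure at most $3\nu/r\le1/\lambda$. ∎

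**Passing through the tree.** For each internal node $u$, let the table $O_{PQ,u}(v,w;j)$ say that $uj$ is a node and $P_{t^+(uj)}(v)=Q_{t^+(uj)}(w)$. Add the following rules.

1. If $P_{t(u)}(v)=Q_{t(u)}(w)$, then $E_{PQ,u}(v,w;0)$.
2. If $O_{PQ,u}(v,w;j)$ and $uj$ is not the last child, then $E_{PQ,u}(v,w;j+1)$.
3. If $O_{PQ,uj}(v,w;j')$ and $ujj'$ is the last child of $uj$, then $O_{PQ,u}(v,w;j)$.
4. At a leaf $uj$: if the $P$-segment of $\hat y(v)$ equals the $Q$-segment of $\hat y(w)$, as computed by Lemma 11, then $O_{PQ,u}(v,w;j)$.
5. (Final rule.) At the root: if $O_{XX}(v,w;p-1)$ and $v\ne w$, then false.

Rules 1–4 are true in $\mathfrak A$, and the premises of rule 5 imply $X_T(v)=X_T(w)$. This gives Proposition 7(1).

Traverse the tree from left to right. Rule 1 makes the first child of a ready node ready. At a ready leaf, add the set in Lemma 13 to $B$. On the new $U(B)$ every claimed $\hat y$ is correct, so rule 4 makes all true $O$-entries for this leaf present. Rules 2 and 3 pass these to the next sibling, making it ready, or up to the parent.

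Different parents of leaves have different levels. So the total measure added to $B$ is at most
$$\sum_t19m_t/\ell_t\le19\sum_t1/m_t\le\beta/2,$$
and Lemma 8 applies throughout.

At the end, all true entries $O_{XX}(v,w;p-1)$ at the root are present on $U$. By Lemma 8(a), one of them has $v\ne w$, contradicting rule 5. This proves Proposition 7 and Theorem 2. ∎

## 4. Proof of Theorem 3

Take the construction for $k=2$. Its symbols are binary, and it uses neither the order nor the disjunctive rule. In each translated rule, the relational atoms lie on distinct pairs of distinct variables. Indeed, $\mathrm{Eq}$ is applied only to distinct variables, and table atoms, $\mathrm{Eq}$ formulas and bridges all use fresh variables. Each rule has at most one other relational atom.

**One shape for all rules.** Add a symbol $F$ that is empty in $\mathfrak A$ and a symbol $J$ that holds on all pairs. In the final rule, drop $v\ne w$ and replace "false" by $F(y,y')$, with fresh $y,y'$.

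Pad all rules to the same variables $x_1,\dots,x_h$, with the conclusion on $(x_1,x_2)$, and put a $J$-premise on every unused pair. Add one more rule of this shape, all of whose atoms are $J$. Only the modified final rule fails in $\mathfrak A$.

**Tags.** Take a set of *tags* $[h]\times[n_1]$. Give each pair of tags with different first coordinates a random orientation and a random symbol $R$, independently, and call it an *$R$-slot*. An *instance* $I$ of a rule assigns to its variables tags $I(1),\dots,I(h)$ with distinct first coordinates, so that each $R$-atom goes to an $R$-slot.

Given an $R$-slot and a rule with conclusion $R$, there are $n_1$ disjoint candidate ways to extend the slot to an instance. They succeed independently, each with probability bounded below by a positive constant. So we can fix a constant $n_1$ and a choice of slots for which all these extensions exist and every symbol has a slot.

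**The graph $G$.** Its vertices are divided into classes of size $|V|$:

- a *main class* $V\times\{\tau\}$ for each tag $\tau$, of weight $2$;
- a *marker class* $M_{I,i}$ for each instance $I$ and $i\in[h]$, of weight $i+2$;
- *anchor classes* $C_1,\dots,C_{h+2}$.

For an $R$-slot $(\tau,\tau')$, join $(v,\tau)$ to $(w,\tau')$ exactly when $R(v,w)$ holds in $\mathfrak A$. Join $M_{I,i}$ completely to $V\times\{I(i)\}$ and to each $M_{I,i'}$ with $i'\ne i$. Make each anchor class a clique, and join each class of weight $a$ completely to $C_1,\dots,C_a$. There are no other edges. The number $n$ of vertices is a constant multiple of $|V|$.

**The graph $H$.** For an instance $I$, take one vertex from each $V\times\{I(i)\}$, one from each $M_{I,i}$, and $2h+1$ from each anchor class. Join all pairs of main vertices except the first two. Take all other adjacencies as in $G$. The resulting graph $H$ is independent of $I$ and $p$.

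**There are few copies.** Consider an induced embedding of $H$ in $G$. The non-anchor part of $G$ is $2h$-colourable, so each anchor clique of $H$ sends some vertex into an anchor class. These $h+2$ images are pairwise non-adjacent, so there is exactly one in each anchor class.

An anchor vertex of $G$ is adjacent to at most one of them, while a vertex of weight $a\ge2$ is adjacent to exactly $a$. Hence the embedding preserves weights. The markers of $H$ form a clique, so their images belong to a single instance $I$. The $i$-th main vertex must then lie in $V\times\{I(i)\}$.

The main vertices therefore give a violation of the rule of $I$ in $\mathfrak A$, which must be the final rule. So two specified main vertices have the same value of $X_T$. There are at most $n^{|V(H)|}/p_T\le n^{|V(H)|}/A_2(p)$ such embeddings.

**Many changes are needed.** Suppose $G'$ is induced-$H$-free and differs from $G$ on at most $\varepsilon n^2$ pairs. Fix a small constant $\zeta>0$. Let $V_0$ consist of those $v$ for which every $(v,\tau)$ lies in at most $\zeta|V|$ changed pairs. Then $\mu(V_0)=1-O(\varepsilon)$.

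Define $\mathfrak M$ on $V_0$ by letting $R(v,w)$ hold when $(v,\tau)(w,\tau')$ is an edge of $G'$ for every $R$-slot $(\tau,\tau')$. It differs from $\mathfrak A$ on $O(\varepsilon)|V|^2$ pairs.

Suppose a padded rule fails in $\mathfrak M$ at $v_1,\dots,v_h$. Some slot of its conclusion gives a non-edge. Extend this slot to an instance $I$. In $G'$, the vertices $(v_i,I(i))$ induce a complete graph minus the first pair. Choose the markers and anchors at random from their classes. With probability $1-O(\zeta+\varepsilon)-o(1)>0$ they are distinct, and no chosen pair involving one of them was changed. This gives an induced $H$, a contradiction. So $\mathfrak M$ satisfies all the padded rules.

Applying the all-$J$ rule with random $v_3,\dots,v_h$ shows that $J$ holds on every pair of $V_0$. The unpadded rules therefore hold too. The premises of the final rule are never satisfied, since otherwise $F$ would hold on all of $V_0^2$, although it is empty in $\mathfrak A$. Thus $\mathfrak M$ satisfies $\Phi$.

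When $p$ is about a sufficiently small constant times $1/\varepsilon$, this contradicts Proposition 7(2). Theorem 3 follows. ∎

## References

1. N. Alon, O. Ben-Eliezer, E. Fischer, *Testing hereditary properties of ordered graphs and matrices*, FOCS 2017; arXiv:1704.02367.
2. N. Alon, E. Fischer, M. Krivelevich, M. Szegedy, *Efficient testing of large graphs*, Combinatorica 20 (2000).
3. N. Alon, A. Shapira, *A separation theorem in property testing*, Combinatorica 28 (2008).
4. T. Austin, T. Tao, *Testability and repair of hereditary hypergraph properties*, Random Structures Algorithms 36 (2010).
5. M. Blum, M. Luby, R. Rubinfeld, *Self-testing/correcting with applications to numerical problems*, J. Comput. System Sci. 47 (1993).
6. D. Conlon, J. Fox, *Bounds for graph regularity and removal lemmas*, Geom. Funct. Anal. 22 (2012).
7. P. Erdős, R. Rado, *Combinatorial theorems on classifications of subsets of a given set*, Proc. London Math. Soc. (3) 2 (1952).
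8. J. Fox, *A new proof of the graph removal lemma*, Ann. of Math. 174 (2011).
9. A. Frieze, R. Kannan, *Quick approximation to matrices and applications*, Combinatorica 19 (1999).
10. W. T. Gowers, *Lower bounds of tower type for Szemerédi's uniformity lemma*, Geom. Funct. Anal. 7 (1997).
11. G. Moshkovitz, A. Shapira, *A tight bound for hypergraph regularity*, Geom. Funct. Anal. 29 (2019).
12. OpenAI, *Polynomial removal fails for ordered binary matrices*, preprint, 2026, github.com/openai/math.
13. C. H. Papadimitriou, *A note on the expressive power of Prolog*, Bull. EATCS 26 (1985).
14. V. Rödl, M. Schacht, *Generalizations of the removal lemma*, Combinatorica 29 (2009).
15. I. Z. Ruzsa, E. Szemerédi, *Triple systems with no six points carrying three triangles*, Colloq. Math. Soc. János Bolyai 18 (1978).
16. L. J. Schulman, D. Zuckerman, *Asymptotically good codes correcting insertions, deletions, and transpositions*, IEEE Trans. Inform. Theory 45 (1999).
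17. T. Tao, *A variant of the hypergraph removal lemma*, J. Combin. Theory Ser. A 113 (2006); and *Szemerédi's regularity lemma revisited*, Contrib. Discrete Math. 1 (2006).
18. H. Towsner, *A removal lemma for ordered hypergraphs*, arXiv:2101.09769.
19. Z. Wang, *A four-by-four obstruction to polynomial removal for ordered binary matrices*, arXiv:2610.15370.
20. Y. Zhao, *Hypergraph limits: a regularity approach*, Random Structures Algorithms 47 (2015).
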